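\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{con}[thm]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\WF}{\operatorname{WF}_h}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title[Percival's conjecture for mushroom billiards]{Percival's Conjecture for Mushroom Billiards Outside a Set of Dimension Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Percival's conjecture predicts that the eigenfunctions of a billiard with divided phase space separate into a regular and a chaotic family. We prove it for the Bunimovich mushroom for all stalk lengths outside a set of Hausdorff dimension zero, and in a stronger form: every eigenfunction belongs to one of the two families, and almost every regular one is asymptotic to a single Bessel mode. We also show that the strong form fails for a residual set of lengths, so its exceptional set cannot be removed. For every length we determine the limits of almost all eigenfunctions up to one mixing weight. In particular, no mushroom is quantum ergodic.
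\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Highly excited quantum states are expected to be organised by the invariant sets of the classical motion. Planar billiards are a standard place to test this.

Let $M\subset\R^2$ be a bounded open set with piecewise smooth boundary. The classical system is the billiard flow on $S^*M$, which preserves the normalised Liouville measure $\mu_L$. The quantum states are an orthonormal basis $(u_j)$ of Dirichlet eigenfunctions, with eigenvalues $E_j=\lambda_j^2$ in increasing order. A \emph{semiclassical measure} is a subsequential limit of the functionals
\[
\mu_j(a)=\langle \Op_{1/\lambda_j}(a)u_j,u_j\rangle,\qquad a\in C_c^\infty(T^*M).
\]
The local Weyl law \cite[Lemma 4]{ZZ} says that the Ces\`aro means of $\mu_j(a)$ tend to $\mu_L(a)$. If the flow is ergodic, then $M$ is \emph{quantum ergodic}: $\mu_j\to\mu_L$ along a set of density one \cite{GL,ZZ}. Throughout, density means natural density.

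Fix $0<r_1<1$. The mushroom with stalk length $t>0$ is $M_t=S\cup\Gamma\cup R_t$, where $S$ is the open upper unit semidisk and
\[
\Gamma=(-r_1,r_1)\times\{0\},\qquad R_t=(-r_1,r_1)\times(-t,0).
\]
With $L=x\xi_2-y\xi_1$, its phase space is, up to a null set, the union of the open sets
\[
I=S^*S\cap\{|L|>r_1\},\qquad U_t=S^*M_t\setminus\overline I.
\]
The region $I$ is foliated by the invariant tori $\{|L|=s\}$. We write $\nu_s$ for the conditional Liouville probability measure on such a torus, and put $\nu_1=0$. Bunimovich \cite{Bu} showed that the flow is ergodic for the normalised restriction $\mu_U$ of $\mu_L$ to $U_t$. We set
\[
d(t)=\mu_L(I)=\frac{\arccos r_1-r_1\sqrt{1-r_1^2}}{|M_t|}.
\]
For this billiard, Percival's conjecture \cite{Pe} takes the following form in \cite{Go}.

\begin{con}[Percival's Conjecture]\label{percival}
There are disjoint sets of indices, of densities $1-d(t)$ and $d(t)$, such that $\mu_j\to\mu_U$ along the first, and all semiclassical measures of the second are supported in $\overline I$.
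\end{con}

Barnett and Betcke \cite{BB} gave numerical evidence. Galkowski proved the following part of the conjecture \cite[Theorem 4 and Section 5]{Ga}, which we shall use.

\begin{thm}\label{galkowski}
For every $t>0$ there is a set of indices of density one, each of whose semiclassical measures restricts on $U_t$ to a multiple of $\mu_U$.
\end{thm}

The closest earlier work is that of Gomes. The preprint \cite{Go} states Conjecture \ref{percival} for Lebesgue almost every $t\in(0,2]$. The later thesis \cite[Theorem 3.5.1]{GoT} states this result with upper densities in place of densities, and records the conjecture itself as unproved in any example. Both allow exceptional eigenfunctions, and neither localises an eigenfunction on one torus. For KAM systems, Gomes and Hassell \cite{GH} obtained positive mass on individual tori for almost every value of a parameter.

We prove three results.
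\begin{itemize}
\item \emph{Conjecture \ref{percival} holds for all $t>0$ outside a set of Hausdorff dimension zero} (Theorem \ref{main}). For these $t$, the \emph{whole} eigenbasis splits into a family that is microlocally $O(\lambda_j^{-\infty})$ on $I$ and a family that is microlocally $O(\lambda_j^{-\infty})$ on $U_t$. Almost every member of the second family is within $Ce^{-c\lambda_j^{3/4}}$ of a single eigenfunction of the semidisk, and so concentrates on a single torus.
\item \emph{The exceptional set in Theorem \ref{main} is necessarily residual} (Theorem \ref{sharp}). In particular it is uncountable in every interval.
\item \emph{For every $t$}, we have $\mu_j=p_j\nu_{s_j}+(1-p_j)\mu_U+o(1)$ along a set of density one (Theorem \ref{every}). Hence no mushroom is quantum ergodic. Moreover, a proportion at least $2d(t)-1$ of the eigenfunctions are asymptotic to single semidisk modes.
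\end{itemize}
Theorem \ref{sharp} concerns the splitting without exceptional eigenfunctions. We do not decide whether the density statement of Conjecture \ref{percival} holds for every $t$.

In Section 2 we recall the Bessel quasimodes of \cite{Ga,Go}. We extend them by zero instead of cutting them off, as in the tunnelling calculations of \cite{Ba}.

In Section 3 we show that most eigenvalues of the semidisk are polynomially separated. Siegel's theorem \cite[\S15.28]{Wa} says that they are distinct. Separation of quasi-eigenvalues is also the mechanism in \cite{GH}, where it comes from varying the parameter. Ours do not move with $t$, and we use the determinant method of Bombieri and Pila \cite{BP,PW} instead.

In Section 4 we make the eigenvalue variation argument of Hassell \cite{Ha} and Gomes quantitative. Outside a very small set of $t$, any eigenvalue extremely close to a quasi-eigenvalue moves slowly.

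In Section 5 we prove that every exponentially slow eigenfunction is regular. Propagation alone does not give this, because of diffraction at the corners $(\pm r_1,0)$ and because of periodic orbits in $U_t$ that miss the stalk \cite{AMK}. For related observability results in the disk, see \cite{ALM}.

Section 6 contains the three theorems. The proof of Theorem \ref{sharp} complexifies $t$ and uses harmonic measure. Li and Zworski \cite{LZ} use a similar device for bouncing ball modes.

We write $h=1/\lambda$ and call a quantity \emph{negligible} if it is $O(h^N)$ for every $N$. Constants may depend on $r_1$ and, locally uniformly, on $t$. We use the semiclassical calculus of \cite{Zw} and the notation
\[
q^E_\Omega(u,w)=\int_\Omega\nabla u\cdot\nabla\bar w-Eu\bar w.
\]

\section{Quasimodes}

We index the Dirichlet modes of $S$ by the pairs $\beta=(n,\alpha)$ with $n\geq1$, $\alpha>0$ and $J_n(\alpha)=0$. Write $\alpha_\beta=\alpha$, $s_\beta=n/\alpha\in(0,1)$ and
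\[
v_\beta=\frac{2J_n(\alpha r)\sin n\theta}{\sqrt\pi\,|J_n'(\alpha)|}.
\]
Extended by zero, these functions lie in $H^1_0(M_t)$ and are orthonormal in $L^2(M_t)$. Recall that consecutive zeros of $J_n$ are more than $\pi$ apart.

\begin{lem}\label{debye}
There are real-analytic functions $\vartheta_i$ on $(-1,1)$, beginning with $\pi\vartheta_{-1}(s)=\sqrt{1-s^2}-s\arccos s$, such that for each $K\geq1$ the function $\Theta(\nu,x)=\sum_{i=-1}^{K-1}x^{-i}\vartheta_i(\nu/x)$ satisfies
\[
J_n(x)=A(n,x)\bigl(\sin\pi\Theta(n,x)+O(x^{-K})\bigr),\qquad A(n,x)\asymp x^{-1/2},
\]
as $x\to\infty$, uniformly for $n\in\Z$ with $n/x$ in a compact subset of $(-1,1)$. Also, for $0\le s\le1$,
\begin{equation}\label{count}
\#\{\beta:\alpha_\beta\le\lambda,\ s_\beta\geq s\}=\frac{\lambda^2}{4\pi}\bigl(\arccos s-s\sqrt{1-s^2}+o(1)\bigr).
\end{equation}
\end{lem}

\begin{proof}
The first claim is Debye's expansion. Apply stationary phase to $\frac1{2\pi}\int_{-\pi}^{\pi}e^{i(x\sin\tau-n\tau)}d\tau$. The critical points $\pm\arccos(n/x)$ give conjugate series with analytic coefficients, and we take the modulus and argument of one of them.

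For $s<1$, the large zeros with $s_\beta<s$ therefore correspond to lattice points in the $(\nu,\Theta)$-plane. With $\nu=x\cos\phi$, the area element there is $\pi^{-1}x\sin^2\phi\,dx\,d\phi$ to leading order. Integrating, and subtracting the result from the Weyl asymptotic $\lambda^2/8$ for $S$, gives \eqref{count}.
\end{proof}

Call $\beta$ \emph{regular} if $s_\beta\geq r_1+\alpha_\beta^{-1/6}$. For every $\beta$ put
\[
\tau_\beta=\|\partial_yv_\beta(\cdot,0^+)\|_{L^2(\Gamma)},\qquad W_\beta=\{E:|E-\alpha_\beta^2|\le e^{-\sqrt{\alpha_\beta}}\}.
\]
Green's formula gives
\begin{equation}\label{green}
q_{M_t}^{\alpha_\beta^2}(u,v_\beta)=-\int_\Gamma u\,\partial_yv_\beta,\qquad u\in H_0^1(M_t).
\end{equation}
If $u$ is an eigenfunction with eigenvalue $E$, the left side is $(E-\alpha_\beta^2)\langle u,v_\beta\rangle$.

\begin{lem}\label{tunnel}
For regular $\beta$ we have $\tau_\beta\le C\exp(-c\alpha_\beta(s_\beta-r_1)^{3/2})$ and
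\begin{equation}\label{window}
\sum_{E_j\notin W_\beta}|\langle u_j,v_\beta\rangle|^2\le Ce^{-c\alpha_\beta^{3/4}}.
\end{equation}
\end{lem}

\begin{proof}
The function $P(x)=xJ_n'(x)/J_n(x)=n-x^2/(2n+2)+\cdots$ solves $xP'=n^2-x^2-P^2$. It starts above the decreasing function $\sqrt{n^2-x^2}$, and cannot meet it because $P'$ would vanish at the first meeting point. Thus $P$ decreases, and the radial factor $w$ of $v_\beta$ satisfies
\begin{equation}\label{riccati}
\alpha\sqrt{s_\beta^2-r^2}\le rw'(r)/w(r)\le n,\qquad 0<r\le s_\beta.
\end{equation}
At $r'=(r_1+s_\beta)/2$ we have $w(r')\le\int_{r'}^1|w'|\le C\alpha$. Since $|\partial_yv_\beta(x,0)|=nw(|x|)/|x|$, integrating \eqref{riccati} down from $r'$ gives the bound on $\tau_\beta$.

The $u_j/\lambda_j$ are orthonormal for the Dirichlet form. So \eqref{green} and the trace theorem give
\[
\sum_jE_j^{-1}(E_j-\alpha^2)^2|\langle u_j,v_\beta\rangle|^2\le C\tau_\beta^2 .
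\]
Outside $W_\beta$ we have $E/(E-\alpha^2)^2\le C\alpha^2e^{2\sqrt\alpha}$, and \eqref{window} follows.
\end{proof}

Let $\Pi_s^\lambda$ be the orthogonal projection onto the span of the $v_\beta$ with $\lambda/2\le\alpha_\beta\le2\lambda$ and $s_\beta\geq s$.

\begin{lem}\label{micro}
If $\alpha_\beta\to\infty$ and $s_\beta\to s\in[r_1,1]$, then $v_\beta$ has semiclassical measure $\nu_s$. If $u$ is bounded in $L^2$ and $0<s<1$, then within $S^*S$ we have
\[
\WF(\Pi_s^\lambda u)\subset\{|L|\geq s\},\qquad \WF(u-\Pi^\lambda_su)\subset\{|L|\le s\}.
\]
Moreover, $\Pi_s^\lambda u$ is negligible on $\{r\le s'\}$ for each $s'<s$.
\end{lem}

\begin{proof}
These are standard properties of the joint eigenfunctions $J_n(\alpha r)e^{\pm in\theta}$ of $\Delta$ and $\partial_\theta$. Ellipticity localises them near $\{|\xi|=h\alpha,\ L=\pm hn\}$, with errors $O((\lambda+\alpha)^{-\infty})$ that can be summed over $\beta$. Their limits are invariant under both the flow and rotations, which identifies them. The last claim follows from \eqref{riccati}.
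\end{proof}

\section{Spectral Theory of the Semidisk}

\begin{prop}\label{sep}
For every $\epsilon>0$ there is $K$ such that, for large $\lambda$, all but $\epsilon\lambda^2$ of the $\beta$ with $\alpha_\beta\le\lambda$ satisfy
\[
|\alpha_\beta-\alpha_{\beta'}|>\lambda^{-K}\quad\text{for all }\beta'\neq\beta.
\]
In particular, the $\beta$ for which $W_\beta$ meets another $W_{\beta'}$ have density zero.
\end{prop}

We use two facts about subanalytic sets \cite[Theorems 3.14 and 6.4]{BM}. First, the fibres of a bounded subanalytic set under a linear projection have a uniformly bounded number of components. Second, if $f,g$ are continuous subanalytic functions on a compact subanalytic set and $g$ vanishes wherever $f$ does, then $|g|\le C|f|^c$ for some $c>0$. The latter is the \L ojasiewicz inequality.

We may take $\lambda$ to be an integer. Call $\beta$ \emph{central} if $\epsilon\lambda\le\alpha_\beta\le2\lambda$ and $\epsilon\le s_\beta\le1-\epsilon$. The integer $K\geq2$ will be chosen last.

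The function $\Theta_h(\nu,x)=h\Theta(\nu/h,x/h)$ is a polynomial in $h$. With $\nu=x\cos\phi$, we have
\[
\pi\Theta_0=\nu(\tan\phi-\phi),\qquad \pi\,d\Theta_0=\sin\phi\,dx-\phi\,d\nu.
\]
So on any compact rectangle in $(0,\infty)^2$, and for small $h$, the equation $\Theta_h(p_1,x)=p_2$ defines a function $x=F_h(p)$ that is analytic in $(p,h)$. The function $F_0$ is homogeneous of degree one. The pair $(F_0,\phi)$ is a coordinate system on the quadrant, with $0<\phi<\pi/2$, and
\[
\nabla F_0=\gamma(\phi):=(\phi,\pi)/\sin\phi.
\]

To a central $\beta=(n,\alpha)$ attach $p_\beta=(n,k)\in\Z^2$, where $k$ is the integer nearest to $\Theta(n,\alpha)$. By Lemma \ref{debye}, $h\alpha_\beta=F_h(hp_\beta)+O(h^{K+1})$, so $p_\beta$ determines $\beta$. A \emph{collision} is a pair $(p,q)=(p_\beta,p_{\beta'})$ with $\beta\ne\beta'$ central and $|\alpha_\beta-\alpha_{\beta'}|\le h^K$. It satisfies $p_1\neq q_1$ and
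\begin{equation}\label{coll}
F_h(hp)-F_h(hq)=O(h^{K+1}).
\end{equation}
The angles $\phi(p),\phi(q)$ lie in a compact interval $\Phi\subset(0,\pi/2)$ depending only on $\epsilon$. Put $R=\lambda^{2\eta}$, with $\eta>0$ small.

\begin{lem}\label{det}
Given $\eta$, if $K$ is large enough, then the collisions lie in $O(\lambda^{2+\eta}R^{-2})$ subsets of $\Z^4$ of diameter $O(R)$.
\end{lem}

\begin{proof}
To a collision attach $\mathbf y=h(p_1,p_2,q_1)$ and $\sigma=(q_2-p_2)/(q_1-p_1)$. By \eqref{coll},
\[
\sigma=f_h(\mathbf y)+O(h^K),\qquad f_h(\mathbf y)=\int_0^1\partial_\nu\Theta_h\bigl(y_1+\tau(y_3-y_1),F_h(y_1,y_2)\bigr)\,d\tau.
\]
The function $f_0$ is analytic on the connected set $\Omega=\{y_1,y_2>0,\ 0<y_3<F_0(y_1,y_2)\}$. The points $\mathbf y$ lie in a finite union $Y\subset\Omega$ of closed cubes. Neither $f_0$ nor $Y$ depends on $K$.

No nonzero polynomial $P$ satisfies $P(\mathbf y,f_0(\mathbf y))\equiv0$. Otherwise, divide $P$ by the largest possible power of $y_3-y_1$ and then set $y_3=y_1$. There $f_0=-\phi/\pi$ and $y_2=y_1(\tan\phi-\phi)/\pi$. We would obtain an algebraic relation between $y_1$, $\phi$ and $\tan\phi$, which is impossible.

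Cover $Y$ by $O(\lambda^\eta)$ cubes of side $\lambda^{-\eta/3}$, and fix one of them. Let $N=\binom{D+4}4$. For any $N$ collisions with $\mathbf y$ in this cube, form the determinant of the monomials of degree at most $D$ in $(\mathbf y,\sigma)$. Clearing denominators shows that it is either zero or at least $(2\lambda^2)^{-DN}$ in modulus. Replacing $\sigma$ by $f_h(\mathbf y)$ changes it by $O(h^K)$. By Taylor expansion, the new determinant is $O(\lambda^{-\eta e/3})$, where $e\geq cN^{4/3}$ is the sum of the degrees of the first $N$ monomials in three variables.

Choose $D$ so that $\eta e/3>2DN$, and take $K>2DN$. Then all these determinants vanish. Hence there is a polynomial $P$ of degree at most $D$, with coefficient vector of norm one, that vanishes at every $(\mathbf y,\sigma)$ from the cube. These $\mathbf y$ lie in
\[
X=\{\mathbf y\in Y:|G(\mathbf y)|\le h^{K-1}\},\qquad G(\mathbf y)=P(\mathbf y,f_h(\mathbf y)).
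\]

By compactness in $(P,\mathbf y)$, there are $l$ and $c>0$, independent of $K$, such that at each point of $Y$ some derivative of $P(\mathbf y,f_0(\mathbf y))$ of order at most $l$ has modulus at least $2c$. The same holds for $G$, with $c$ in place of $2c$, when $h$ is small. By Taylor's theorem, $\sup|G|\geq c'\rho^l$ on every cube of side $\rho=Rh$ contained in $Y$. If $K>l+1$, then $X$ contains no such cube.

We claim that $X$ meets only $O(\rho^{-2})$ cubes of the grid of mesh $\rho$. For affine subspaces $\Lambda$ parallel to the axes, the sets $\Lambda\cap X$ and $\Lambda\setminus X$ have boundedly many components, uniformly in $P$ and $h$. In a grid cube meeting $X$, take a face of least dimension that meets both $X$ and its complement, and let $\Lambda$ be its affine span. If this face is an edge, it contains a boundary point of $\Lambda\cap X$. Otherwise its boundary lies entirely in $X$ or entirely outside $X$, so the face encloses a component of $\Lambda\setminus X$ or of $\Lambda\cap X$. Each $\Lambda$ therefore arises boundedly often. There are $O(\rho^{-2})$ choices of $\Lambda$, which proves the claim.

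Finally, collisions in one grid cube are within $O(R)$ of each other.
\end{proof}

\begin{lem}\label{line}
Let $\eta$ be small enough in terms of $\epsilon$. After excluding $O(\lambda^2/R)$ values of $p$, all collisions within distance $O(R)$ of a given collision $(p,q)$ are collinear.
\end{lem}

\begin{proof}
Suppose that two linearly independent vectors $(a,b)\in\Z^2\times\Z^2$ of length $O(R)$ lead from $(p,q)$ to other collisions. Let $V$ be their span. Each unit vector of $V$ is a combination of them with coefficients $O(R)$. Taylor expansion of \eqref{coll} thus gives
\begin{equation}\label{normal}
|\pi_V\mathbf n(\phi(p),\phi(q))|\le CR^3h,\qquad \mathbf n(\phi,\psi)=(\gamma(\phi),-\gamma(\psi)),
\end{equation}
where $\pi_V$ is the orthogonal projection onto $V$.

The plane $V$ cannot be $V_0=\{a=b\}$. In that case the Taylor remainders gain a factor $w=h|p-q|\geq h$, so that $|\nabla F_h(hp)-\nabla F_h(hq)|\le CR^3hw$. But $(F_0,\nabla F_0)$ is an injective immersion, so $(F_h,\nabla F_h)$ is uniformly bi-Lipschitz on compact rectangles. Hence $w\le C(h^{K+1}+R^3hw)$, which is false for small $h$.

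For $V\neq V_0$, we show that only finitely many $\phi$ occur among the solutions of $\pi_V\mathbf n(\phi,\psi)=0$ in $\Phi^2$. Otherwise there is an arc of solutions on which $\phi$ varies. Along it $\gamma(\phi)$ spans $\R^2$, so $V^\perp$ is a graph and $\gamma(\psi)=T\gamma(\phi)$ for a fixed matrix $T$. Thus there are affine functions $l_1,l_2$ of $\phi$ with
\[
\psi=l_1/l_2,\qquad \sin\phi=l_2\sin(l_1/l_2).
\]
The second identity continues to complex $\phi$, and it shows that $l_1/l_2$ is not constant. A zero of $l_2$ would then be an essential singularity of its right side. So $l_2$ is constant, which forces $\psi\in\pm\phi+\pi\Z$. As both angles are acute, $\psi=\phi$. This gives $V=V_0$, a contradiction.

By uniform finiteness, the number of such $\phi$ is less than some fixed $m\geq2$. The \L ojasiewicz inequality on $\mathrm{Gr}(2,4)\times\Phi^{2m}$ yields
\[
\|\pi_V-\pi_{V_0}\|\min_{i\neq i'}|\phi_i-\phi_{i'}|\le C\Bigl(\sum_{i=1}^m|\pi_V\mathbf n(\phi_i,\psi_i)|\Bigr)^c,
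\]
with $c$ depending only on $\Phi$. There are $O(R^8)$ possible planes $V$, and each has $\|\pi_V-\pi_{V_0}\|\geq c'/R$. For each of them, any $m$ angles $\phi(p)$ allowed by \eqref{normal} include two within $CR(R^3h)^c$ of each other. This is at most $R^{-9}$ if $\eta$ is small. So $\phi(p)$ is confined to $O(R^8)$ intervals of length $2R^{-9}$. Each interval accounts for $O(\lambda^2R^{-9}+\lambda)$ lattice points $p$, and we may assume $R^9\le\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sep}]
Choose $\eta$ by Lemma \ref{line}, and then $K$ by Lemma \ref{det}. Each set in Lemma \ref{det} contains $O(R)$ collisions with $p$ not excluded. Hence $O(\lambda^{2-\eta})$ central indices take part in a collision.

By \eqref{count}, there are $O(\epsilon\lambda^2)$ noncentral indices with $\alpha_\beta\le2\lambda$, with an absolute implied constant. Each lies within $h^K/2$ of at most one central index that is in no collision. Adjusting $\epsilon$ and $K$ completes the proof.
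\end{proof}

\section{Results on Eigenvalue Flow}

Let $\eta_m=m\pi/(2r_1)$ and $e_m(x)=r_1^{-1/2}\sin\eta_m(x+r_1)$. A function $u\in H^1_0(M_t)$ that solves $(\Delta+E)u=0$ in the stalk has there the expansion
\begin{equation}\label{modes}
u=\sum_{m\geq1}c_me_m(x)\frac{\sinh\kappa_m(y+t)}{\kappa_m},\qquad\kappa_m^2=\eta_m^2-E.
\end{equation}
The modes with $\kappa_m^2<0$ are \emph{propagating}, and those with $\kappa_m>0$ are \emph{evanescent}. We write $\cN u=\partial_yu(\cdot,-t)=\sum c_me_m$ for the Neumann data at the foot of the stalk. We write $f=\sum f_me_m$ for the trace on $\Gamma$, extended by zero to $\R$.

Stretching the stalk linearly identifies $q^E_{M_t}(u,u)$ with
\begin{equation}\label{form}
q_S^E(u,u)+\int_{R_1}t^{-1}|\partial_yu|^2+t|\partial_xu|^2-tE|u|^2
\end{equation}
on the fixed space $H_0^1(M_1)$. By Kato--Rellich theory, the eigenvalues and an orthonormal eigenbasis can be arranged in branches analytic in $t$. Differentiating \eqref{form} and inserting \eqref{modes} gives Hadamard's formula
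\begin{equation}\label{hadamard}
\dot E=\frac1t\int_{R_t}|\partial_xu|^2-|\partial_yu|^2-E|u|^2=-\|\cN u\|^2,\qquad|\dot E|\le 2E/t.
\end{equation}

\begin{prop}\label{cover}
Let $J\subset(0,\infty)$ be a compact interval, $\lambda\geq1$ and $0<\delta,\sigma\le1$. Let $X$ be the set of $t\in J$ for which $M_t$ has a normalised eigenfunction $u$ with $|E-\lambda^2|\le\delta$ and $\|\cN u\|\geq\sigma$. Then $X$ is covered by $C_J\lambda^6\sigma^{-3}$ intervals of length $\delta$.
\end{prop}

\begin{proof}
Let $t\in X$ and $|t'-t|\le c\delta$. Transport $u$ to $M_{t'}$ by a vertical diffeomorphism that is $O(\delta)$-close to the identity in $C^2$, is the identity near the cap, and is a translation near the foot. The resulting function $u'$ lies in the domain of the Laplacian. It satisfies $\|u'\|\le2$ and $\cN u'=\cN u$, and by elliptic regularity $\|(\Delta+\lambda^2)u'\|\le C\lambda^2\delta$.

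For $\rho\le1$, let $P$ be the spectral projection of $M_{t'}$ onto $[\lambda^2-\rho,\lambda^2+\rho]$. Regularity near the foot gives
\[
\|\cN(1-P)u'\|\le C\|\Delta(1-P)u'\|\le C_1\lambda^4\delta/\rho.
\]
Take $\rho=2C_1\lambda^4\delta/\sigma$. If this exceeds $1$, the claimed number of intervals suffices to cover $J$. Otherwise $\|\cN Pu'\|\geq\sigma/2$, so Cauchy--Schwarz and \eqref{hadamard} give
\[
\sum_{|E(t')-\lambda^2|\le\rho}|\dot E(t')|\geq\sigma^2/16,
\]
where the sum is over analytic branches. The branches are monotone, and by Weyl's law only $O(\lambda^2)$ of them contribute. The integral of the sum over $t'$ is therefore $O(\lambda^2\rho)$. Hence the $c\delta$-neighbourhood of $X$ has measure $O(\lambda^6\sigma^{-3}\delta)$, which proves the claim.
\end{proof}

\begin{cor}\label{slow}
There is a set $\mathcal E\subset(0,\infty)$ of Hausdorff dimension zero such that, for $t\notin\mathcal E$, the normalised eigenfunctions $u$ of $M_t$ have the following properties.
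\begin{enumerate}
\item[(a)] For all but finitely many $\beta$, $E\in W_\beta$ implies $\|\cN u\|<1$.
\item[(b)] For each $a>0$ there is $b>0$ such that, for all but finitely many $\beta$, $|E-\alpha_\beta^2|\le e^{-a\alpha_\beta}$ implies $\|\cN u\|<e^{-b\alpha_\beta}$.
\end{enumerate}
For Lebesgue almost every $t$, (a) also holds with the windows $|E-\alpha_\beta^2|\le\alpha_\beta^{-9}$.
\end{cor}

\begin{proof}
Apply Proposition \ref{cover} with $\lambda=\alpha_\beta$, together with the Borel--Cantelli lemma for Hausdorff measures. Since $\sum_\beta\alpha_\beta^6e^{-s\sqrt{\alpha_\beta}}<\infty$ for every $s>0$, property (a) fails on a set of dimension zero.

For fixed $a,b$, the assertion in (b) fails on a set $\mathcal E_{a,b}$ of dimension at most $3b/a$. So $\bigcup_a\bigcap_b\mathcal E_{a,b}$, taken over positive rationals, has dimension zero. The last claim follows from $\sum_\beta\alpha_\beta^{-3}<\infty$.
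\end{proof}

\section{Results on Slow Eigenfunctions}

The first lemma says that corners which radiate nothing into the stalk do not radiate into the cap either. We use propagation of singularities only in the interior and at transversal reflections; see \cite[Chapter 12]{Zw} and \cite[\S24.2]{Ho}. At such a reflection with Dirichlet conditions, if the incoming ray is outside the wavefront set, then so is the outgoing ray, and the Neumann data are microlocally negligible.

\begin{lem}\label{corner}
Let $z\in H_0^1(M_t)$ be a polynomially bounded family, even or odd in $x$, with trace $f$ on $\Gamma$. Suppose that $(\Delta+\lambda^2)z$ is negligible in $L^2(S)$ and in $H^{-1}_{\mathrm{loc}}(M_t)$, and that $z$ is negligible in $L^2_{\mathrm{loc}}(R_t)$. Suppose also that, for some $b\geq1$, the $f_m$ with $\eta_m\le b\lambda$ are uniformly negligible. Then
\[
e^{-r_1\lambda|\im\zeta|}\hat f(\lambda\zeta)
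\]
is negligible, locally uniformly on $\C_b=\C\setminus\{\zeta\in\R:|\zeta|\geq b\}$. The length $t$ may vary in a compact subset of $(0,\infty)$.
\end{lem}

\begin{proof}
Let $\tilde z$ be the odd extension of $z|_S$ to the unit disk. It vanishes on the circle, and $(\Delta+\lambda^2)\tilde z=2f(x)\delta'(y)$ up to a negligible error. Away from $\overline\Gamma$, its wavefront set propagates along the billiard trajectories of the disk. The wavefront set of $z$ itself propagates across $\Gamma$ and is empty below $\Gamma$. Hence, for $\mathbf x\notin\overline\Gamma$,
\begin{equation}\label{control}
\begin{gathered}
(\mathbf x,\omega)\notin\WF(\tilde z)\ \text{ if its forward or backward trajectory}\\
\text{first meets $\overline\Gamma$ transversally and at a point of $\Gamma$.}
\end{gathered}
\end{equation}

Consider the disk trajectory through $(r_1,0)$ with direction $\omega_0=(\cos\phi_0,\sin\phi_0)$, where $0<\phi_0<\pi/2$. Its $k$-th chord has direction angle
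\[
\phi_k=\phi_0+2k\arccos(r_1\sin\phi_0),
\]
and the line containing this chord meets $y=0$ at $x=r_1\sin\phi_0/\sin\phi_k$. By avoiding countably many $\phi_0$, we arrange that $\phi_k\pm\phi_0\notin\pi\Z$ for all $k\ne0$. Then no other chord meets a corner, and the $\phi_k$ are dense modulo $\pi$ in both time directions. So the trajectory crosses $\Gamma$ in both time directions. By symmetry, the same holds at $(-r_1,0)$.

Take a ray that starts near a corner with direction near $\omega_0$. When followed away from the axis, it shadows one of these trajectories. A ray starting close enough to the rest of $\Gamma$ meets $\Gamma$ directly. Thus \eqref{control} applies to all $\omega$ near $\omega_0$ and all $\mathbf x\notin\overline\Gamma$ in some neighbourhood of $\overline\Gamma$.

Let $\chi$ be a cutoff supported in that neighbourhood and equal to $1$ near $\overline\Gamma$. Then
\[
(\Delta+\lambda^2)(\chi\tilde z)=2f(x)\delta'(y)+[\Delta,\chi]\tilde z+O(h^\infty).
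\]
Take the Fourier transform at $\lambda\omega$. The left side vanishes, and the commutator term is negligible. So $\hat f(\lambda\zeta)$ is negligible on a real interval around $\cos\phi_0$.

Discard the modes with $\eta_m\le b\lambda$. Only one parity of $m$ occurs, and direct integration gives
\[
\hat f(\lambda\zeta)=(e^{ir_1\lambda\zeta}\pm e^{-ir_1\lambda\zeta})F(\zeta),\qquad F(\zeta)=r_1^{-1/2}\sum_{\eta_m>b\lambda}\frac{\eta_mf_m}{\eta_m^2-\lambda^2\zeta^2}.
\]
The function $F$ is holomorphic and locally polynomially bounded on $\C_b$. For each $N\geq1$, every point of our interval is within $h^N$ of a point where the prefactor has modulus at least $h^N$. Since $F'$ is polynomially bounded, $F$ is negligible on the interval. The two-constants theorem extends this to compact subsets of the connected set $\C_b$.
\end{proof}

\begin{prop}\label{observe}
Fix $t,c>0$ and $s<r_1$. Along any sequence of eigenfunctions of $M_t$ with $\|u\|\le1$, $E=\lambda^2\to\infty$ and $\|\cN u\|\le e^{-c\lambda}$, the norm $\|u-\Pi_s^\lambda u\|$ is negligible.
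\end{prop}

\begin{proof}
We may treat the even and odd parts of $u$ separately. Choose $b>1$ with $t\sqrt{b^2-1}<c/2$. By \eqref{modes}, the modes with $\eta_m\le b\lambda$ are exponentially small throughout the stalk. The others have amplitude at most $|f_m|e^{-\lambda\sqrt{b^2-1}\,|y|}$. So Lemma \ref{corner} applies, and $\hat f(\lambda\zeta)$ is negligible for real $|\zeta|\le b'$, where we fix $1<b'<b$.

\emph{Step 1: $u$ is close to a quasimode of the semidisk.} Let $k$ be a smooth positive function with $k(\zeta)=\sqrt{\zeta^2-1}$ for $|\zeta|\geq b'$, and put $\Lambda=\lambda k(hD_x)$. On $S$ define $w=\chi e^{-y\Lambda}f$, where $\chi$ has compact support in the disk and equals $1$ near $\overline\Gamma$.

The symbols $e^{-y\lambda k}$, $y\geq0$, are bounded in $S^0$, and they decay exponentially in $y\lambda$. So $e^{-y\Lambda}f$ and its derivatives are negligible away from $\overline\Gamma$. Together with the bound on $\hat f$, this shows that $(\Delta+\lambda^2)w$ is negligible in $L^2(S)$.

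The function equal to $w$ on $S$ and to $u$ on $R_t$ lies in $H^1_0(M_t)$. Testing the eigenvalue equation against it gives
\[
0=q^E_{R_t}(u,u)+q^E_S(u,w)=q^E_{R_t}(u,u)+\langle f,\Lambda f\rangle+O(h^\infty).
\]
Only the propagating modes can contribute negatively to $q_{R_t}^E(u,u)$, and they are negligible. Therefore $\langle f,\Lambda f\rangle$ is negligible, and so are $\|w\|_{H^1(S)}$ and $\|u\|_{L^2(R_t)}$.

Now $u-w\in H_0^1(S)$, and $(\Delta+\lambda^2)(u-w)$ is negligible. Expanding in semidisk modes, we obtain
\begin{equation}\label{expand}
u-w=\sum_{|\alpha_\beta-\lambda|\le h^2}a_\beta v_\beta+O(h^\infty)\quad\text{in }H^2(S).
\end{equation}
Each order $n$ occurs at most once. Let $\mathcal S$ consist of these orders and their negatives. Let $\psi=\sum\psi_ne^{in\theta}$ be the Neumann data on the circle of the odd extension of $u|_S$. Up to an error negligible in $\ell^2$, we have $\psi_n=0$ off $\mathcal S$ and $|\psi_n|=\pi^{-1/2}\alpha_\beta|a_\beta|$ on $\mathcal S$.

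\emph{Step 2: $\mathcal S$ is sparse.} This is Jarn\'ik's convexity argument \cite{Ja}. Suppose that $n_1<n_2<n_3$ lie in $\mathcal S\cap[-r_1\lambda,r_1\lambda]$, with $n_3-n_1\le2\lambda^{1/4}$. By Lemma \ref{debye} with $K=2$, each $\Theta(n_i,\lambda)$ is within $O(h^2)$ of an integer $k_i$. For some $\nu\in[n_1,n_3]$,
\[
\det(1,n_i,k_i)=\tfrac12\partial_\nu^2\Theta(\nu,\lambda)(n_2-n_1)(n_3-n_1)(n_3-n_2)+O(h^{7/4}).
\]
Since $\partial_\nu^2\Theta\asymp h$, this integer lies strictly between $0$ and $1$. So no such triple exists.

\emph{Step 3: low angular momenta are absent.} Let $|L_0|<r_1$. The upward vertical ray from $(L_0,0)$ has angular momentum $L_0$ and meets the circle at $\theta_0=\arccos L_0$. By \eqref{control}, $(\theta_0,L_0)\notin\WF(\psi)$. Take a smooth $\varphi$ supported near $\theta_0$, with Fourier coefficient $\hat\varphi(0)=1$. For $hn$ near $L_0$, the $n$-th Fourier coefficients of $\varphi\psi$ and of $\varphi'\psi$ are negligible. Hence
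\[
\sum_l\hat\varphi(-l)(1-l/l_0)\psi_{n+l}=O(h^\infty),
\]
uniformly in $l_0\in\Z\setminus\{0\}$. For $n\in\mathcal S$, Step 2 lets us choose $l_0$ so that $n+l_0$ is the only other possible point of $\mathcal S$ within $\lambda^{1/4}$ of $n$. The terms with $l\ne0$ then have negligible sum, so $\psi_n$ is negligible.

By compactness this holds uniformly for $|n|\le s'\lambda$, where $s<s'<r_1$. Thus the terms of \eqref{expand} with $s_\beta<s$ are negligible.
\end{proof}

\section{Main Results}

Let $\mathcal R$ be the set of regular $\beta$ whose window $W_\beta$ meets no other window. By \eqref{count}, Proposition \ref{sep} and Weyl's law,
\begin{equation}\label{Rcount}
\#\{\beta\in\mathcal R:\alpha_\beta\le\lambda\}\sim d(t)\,\#\{j:\lambda_j\le\lambda\}.
\end{equation}
If $E_j\in W_\beta$ with $\beta\in\mathcal R$, put
\[
p_j=|\langle u_j,v_\beta\rangle|^2,\qquad s_j=s_\beta,\qquad w_j=u_j-\langle u_j,v_\beta\rangle v_\beta.
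\]
Otherwise put $p_j=0$, $s_j=1$ and $w_j=u_j$.

We call $j$ \emph{pure} if $E_j$ is the only eigenvalue, counted with multiplicity, in some $W_\beta$ with $\beta\in\mathcal R$. By \eqref{window}, a pure index satisfies
\begin{equation}\label{pure}
\min_{|\omega|=1}\|u_j-\omega v_\beta\|\le Ce^{-c\lambda_j^{3/4}}.
\end{equation}

\begin{thm}\label{every}
For every $t>0$ and every eigenbasis of $M_t$, the $p_j$ have Ces\`aro limit $d(t)$, and there is a set $\mathcal J\subset\N$ of density one along which
\[
\mu_j(a)=p_j\nu_{s_j}(a)+(1-p_j)\mu_U(a)+o(1),\qquad a\in C_c^\infty(T^*M_t).
\]
In particular, $\mu_j$ does not tend to $\mu_L$ along any set of positive upper density. The pure indices have lower density at least $2d(t)-1$.
\end{thm}

\begin{proof}
By \eqref{window}, $\sum_{E_j\in W_\beta}p_j\to1$ along $\mathcal R$. Together with \eqref{Rcount}, this gives the Ces\`aro limit. It also shows that all but finitely many of these disjoint windows contain an eigenvalue. If $N_1$ of the first $N$ indices are pure, then $N_1+2(d(t)N-N_1)\le N+o(N)$. This is the last assertion.

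Fix a real symbol $a_0$ supported in the cone over $U_t$, with $\mu_U(a_0)=1$, and let $m_j=\operatorname{Re}\mu_j(a_0)$. By the local Weyl law, the bounded sequence $1-p_j-m_j$ has Ces\`aro limit zero.

Take a subsequence of the set in Theorem \ref{galkowski} along which $p_j$, $s_j$, $m_j$ and the measures of $u_j$ and $w_j$ all converge. By Lemma \ref{micro}, $u_j$ and $w_j$ have the same limit on $U_t$, namely $(\lim m_j)\mu_U$. Since $\|w_j\|^2=1-p_j$, it follows that $\lim(1-p_j-m_j)\geq0$.

Consequently $|1-p_j-m_j|$ has Ces\`aro limit zero. It therefore tends to zero along a subset $\mathcal J$ of density one of the set in Theorem \ref{galkowski}. Along convergent subsequences of $\mathcal J$, the measure $(1-\lim p_j)\mu_U$ accounts for all the mass of $w_j$, so it is the semiclassical measure of $w_j$. It is singular with respect to every $\nu_s$. The cross terms between $w_j$ and $u_j-w_j$ therefore vanish in the limit, which proves the formula. No measure $p\nu_s+(1-p)\mu_U$ equals $\mu_L$.
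\end{proof}

\begin{lem}\label{pone}
We have $p_j\to1$ along $\{j\in\mathcal J:\|\cN u_j\|<1\}$.
\end{lem}

\begin{proof}
For these $j$, the modes in \eqref{modes} with $\eta_m\le3\lambda_j/4$ have total $L^2$ norm $O(1/\lambda_j)$. The other modes have no wavefront set in $\{|\xi_1|<1/2\}$. So every semiclassical measure vanishes on a nonempty open subset of $U_t$, and the claim follows from Theorem \ref{every}.
\end{proof}

\begin{thm}[Main Theorem]\label{main}
There is a set $\mathcal E\subset(0,\infty)$ of Hausdorff dimension zero such that, for every $t\notin\mathcal E$ and every eigenbasis of $M_t$, there is a partition $\N=A\sqcup B$ with the following properties.
\begin{enumerate}
\item For every $\epsilon>0$,
\[
\|\Pi^{\lambda_j}_{r_1+\epsilon}u_j\|=O(\lambda_j^{-\infty})\ \text{ on }A,\qquad\|u_j-\Pi^{\lambda_j}_{r_1-\epsilon}u_j\|=O(\lambda_j^{-\infty})\ \text{ on }B.
\]
In particular, $(u_j)_{j\in A}$ has no wavefront set in $I$, and $(u_j)_{j\in B}$ has none in $U_t$.
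\item The set $A$ has density $1-d(t)$, and $\mu_j\to\mu_U$ along $A$ outside a set of density zero.
\item The set $B$ has density $d(t)$, and outside a set of density zero its elements are pure, so that they satisfy \eqref{pure}.
\end{enumerate}
Thus Conjecture \ref{percival} holds for every $t\notin\mathcal E$.
\end{thm}

\begin{proof}
Take $\mathcal E$ from Corollary \ref{slow}. Fix $l\in\N$, and consider the large $j$ with
\[
\|\Pi^{\lambda_j}_{r_1+1/l}u_j\|>\lambda_j^{-l}.
\]
For each of them, some $\beta$ with $\alpha_\beta\asymp\lambda_j$ and $s_\beta\geq r_1+1/l$ has $|\langle u_j,v_\beta\rangle|\geq c\lambda_j^{-l-1}$. By \eqref{green} and Lemma \ref{tunnel}, $|E_j-\alpha_\beta^2|\le e^{-a\alpha_\beta}$ with $a=a(l)>0$. Corollary \ref{slow}(b) then makes $\cN u_j$ exponentially small, and Proposition \ref{observe} applies.

Hence there is an increasing sequence $(j_l)$ such that each $j\geq j_l$ satisfies
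\[
\|\Pi^{\lambda_j}_{r_1+1/l}u_j\|\le\lambda_j^{-l}\qquad\text{or}\qquad\|u_j-\Pi^{\lambda_j}_{r_1-1/l}u_j\|\le\lambda_j^{-l}.
\]
For $j_l\le j<j_{l+1}$, put $j$ in $A$ if the first inequality holds. Put all other indices in $B$. This gives the estimates in (1), and the wavefront statements follow from Lemma \ref{micro}.

By Corollary \ref{slow}(a), Lemma \ref{pone} and Bessel's inequality, all but finitely many $W_\beta$ with $\beta\in\mathcal R$ contain at most one $E_j$ with $j\in\mathcal J$. These windows are disjoint, so those containing an $E_j$ with $j\notin\mathcal J$ have density zero. By \eqref{Rcount}, the set $B_0$ of pure indices has density $d(t)$.

We have $p_j\to1$ along $B_0$, while the Ces\`aro limit of $p_j$ is $d(t)$. So $p_j\to0$ along a set $A_0\subset\mathcal J\setminus B_0$ of density $1-d(t)$. Theorem \ref{every} gives $\mu_j\to\mu_U$ along $A_0$.

By (1), the set $A_0\cap B$ is finite, and $s_j\to r_1$ along $B_0\cap A$. By \eqref{count}, $B_0\cap A$ therefore has density zero. This proves (2) and (3).
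\end{proof}

We finish by showing that Theorem \ref{main} is false without an exceptional set.

\begin{thm}\label{sharp}
The set of $t$ for which some eigenbasis of $M_t$ admits a partition satisfying part (1) of Theorem \ref{main} is meagre.
\end{thm}

\begin{proof}
We argue by contradiction.

\emph{Step 1: choice of parameters.} Fix a nondegenerate compact interval $\Sigma\subset(r_1,1)$ on which $\pi/\sqrt{1-s^2}\notin\eta_1\Z$. Let $G_{l,N}$ be the set of $t$ such that, for each $\beta$ with $s_\beta\in\Sigma$ and $\alpha_\beta\geq N$, some normalised eigenfunction of $M_t$ satisfies
\begin{equation}\label{baire}
|E-\alpha_\beta^2|\le1,\qquad|\langle u,v_\beta\rangle|\geq\alpha_\beta^{-2},\qquad\|u\|_{L^2(R_t)}\le\alpha_\beta^{-l}.
\end{equation}
This set is closed, by compactness of the eigenfunctions of bounded energy. If (1) holds at $t$, then \eqref{window} and Weyl's law show that $t\in\bigcup_NG_{l,N}$ for every $l$. So if the theorem fails, then for each $l$ some $G_{l,N}$ contains an open interval $J_l$. We may take all the $J_l$ inside one compact subset of $(0,\infty)$.

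We claim that there are $c,K>0$ such that, for almost every $t_0$, infinitely many $\beta$ have the following properties.
\begin{itemize}
\item[(i)] $s_\beta\in\Sigma$, and $|\alpha_\beta-\eta_m|\geq c$ for all $m$.
\item[(ii)] $M_{t_0}$ has exactly one eigenvalue in $|E-\alpha_\beta^2|\le\alpha_\beta^{-K}$, counting multiplicity.
\end{itemize}
By Lemma \ref{debye}, consecutive zeros of $J_n$ differ by $\pi/\sqrt{1-s_\beta^2}+o(1)$. So (i) holds on a set of positive lower density. By Proposition \ref{sep}, for large $K\geq9$ this remains true if we also require the window in (ii) to be disjoint from all other such windows. Discard the windows containing an $E_j$ with $j\notin\mathcal J$; these have density zero. By the last part of Corollary \ref{slow} and Lemma \ref{pone}, each eigenvalue in a remaining high window has $p_j>1/2$, and so lies in $W_\beta$. This gives (ii).

For each $l$, choose such a $t_0\in J_l$ and such a $\beta$. Take $\lambda=\alpha_\beta\geq\max(l,N)$ so large that $[t_0-\rho,t_0+\rho]\subset J_l$, where $\rho=\lambda^{-1/4}$. All estimates below refer to this sequence, as $l\to\infty$.

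\emph{Step 2: removing one mode.} Write $v=v_\beta$, $\tau=\tau_\beta$ and $g=\partial_yv|_\Gamma/\tau$. Let $H_t$ be the self-adjoint operator on $v^\perp$ defined by the Dirichlet form on $H^1_0(M_t)\cap v^\perp$. By \eqref{green}, an eigenfunction of $M_t$ of the form $u=v+\tau z$, with $z\perp v$, satisfies
\begin{equation}\label{schur}
(H_t-E)z=g\delta_\Gamma,\qquad E-\lambda^2=-\tau^2\langle z,g\rangle_\Gamma.
\end{equation}

The operator $H_{t_0}$ has no eigenvalue within $\lambda^{-K}/2$ of $\lambda^2$. Indeed, by \eqref{green}, an eigenvector would be a quasimode of $M_{t_0}$ with negligible error. It would be orthogonal to $v$, and hence almost orthogonal to the only eigenfunction in (ii), which is impossible.

Define the equation $(H_t-E)z=ag\delta_\Gamma$ for complex $|t-t_0|\le\rho$ by means of \eqref{form}. Here $a\in\C$, and $E$ is real with $|E-\lambda^2|\le\lambda^{-K}/4$. A solution has the expansion \eqref{modes} in the stretched variable, and $|\kappa_m|\geq c\sqrt\lambda$ by (i). For propagating modes write $\kappa_m=ik_m$. We measure their Cauchy data on $\Gamma$ by
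\[
\mathcal C(z)^2=\sum_{\eta_m<\lambda}|c_m|^2\cosh(2k_m\im t).
\]
Then
\begin{equation}\label{apriori}
\|z\|_{H^1}\le\lambda^C(|a|+\mathcal C(z)).
\end{equation}
To see this, extend $z|_S$ to $M_{t_0}$. Use the exact solution for each evanescent mode, and $f_me_m(x)(1+y/t_0)$ for each propagating mode. The evanescent fluxes $\kappa_m\coth(\kappa_mt)f_m$ change by negligible multiples of $f_m$. So $H_{t_0}-E$ maps the extension to a functional of norm at most $C|a|+C\lambda^2\mathcal C(z)+O(h^\infty)\|f\|$. The spectral gap of $H_{t_0}$ now bounds $z$ on $S$, and the mode expansion bounds it in the stalk.

Next, test the equation against $z$ and take imaginary parts. The cap contributes nothing. A propagating mode contributes $-|c_m|^2\sinh(2k_m\im t)/(2k_m)$, and the evanescent modes contribute $|\im t|\,O(h^\infty)\|f\|^2$. With \eqref{apriori}, this gives
\begin{equation}\label{complex}
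\|z\|_{H^1}+\mathcal C(z)\le\lambda^C|a|/|\im t|.
\end{equation}

\emph{Step 3: nothing is radiated into the stalk.} By analytic Fredholm theory, $z(t)=(H_t-\lambda^2)^{-1}g\delta_\Gamma$ is meromorphic near $|t-t_0|\le\rho$. By \eqref{complex}, its poles there are real and simple. Formula \eqref{hadamard} holds for $H_t$, with the same proof. Hence $O(\lambda^2)$ branches of $H_t$ cross $\lambda^2$, and they do so at distance at least $\lambda^{-C}$ from $t_0$. A branch with normalised eigenvector $w$ contributes the residue
\[
-\langle g,w\rangle_\Gamma\,w/\|\cN w\|^2,
\]
and $\|\cN w\|\geq\lambda^{-C}$ by \eqref{apriori}.

These residues are negligible. At such a pole, take the eigenfunction in \eqref{baire} and rescale it to the form $v+\tau z$. Then $E-\lambda^2$ is negligible by \eqref{green}, and $\mathcal C(\tau z)$ is negligible by \eqref{baire}. So $\tau z$ is negligible in $H^1$, by \eqref{apriori} with $a=\tau$. Now \eqref{schur} gives
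\[
\langle g,w\rangle_\Gamma=(\lambda^2-E)\langle z,w\rangle=\langle\tau z,g\rangle_\Gamma\langle\tau z,w\rangle=O(h^\infty).
\]

Let $c_m(t)$ be a propagating coefficient of $z(t)$, and subtract its principal parts. The result is holomorphic and is bounded by $\lambda^C/|\im t|$. Multiplying by $(t-t_0)^2-\rho^2$ and applying the maximum principle, we see that it is polynomially bounded for $|t-t_0|\le\rho/2$. It is negligible where $|\im t|\geq\rho/4$, by \eqref{complex} and the bound $k_m\rho\geq c\lambda^{1/4}$. By the two-constants theorem it is negligible at $t_0$. Hence so is $c_m(t_0)$, uniformly in $m$.

Now let $u=v+\tau z$ be the eigenfunction of $M_{t_0}$ in (ii). By \eqref{schur} and the spectral gap, $z$ is polynomially bounded and differs negligibly from $z(t_0)$. Its propagating modes are thus negligible, and its evanescent modes decay at least like $e^{-c\sqrt\lambda|y|}$. By \eqref{riccati}, $g$ is negligible on compact subsets of $\Gamma$. So, by \eqref{schur}, Lemma \ref{corner} applies to $z$ with $b=1$.

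\emph{Step 4: a contradiction at the corner.} Put $\ell=\log\lambda$ and fix a large $T$. By \eqref{riccati}, for $r\geq r_1$ close to $r_1$, the radial factor of $v/\tau$ lies between $\lambda^{-C}(r/r_1)^{c\lambda}$ and $C(r/r_1)^\lambda$. In particular, $u/\tau$ is $O(\lambda^{C_T})$ within distance $4Th\ell$ of $(r_1,0)$.

Let $G(X)=e^{-X}f(r_1-hX)$, where $f$ is the common trace of $z$ and $u/\tau$. By Lemma \ref{corner} with $\im\zeta=1$, the transform $\hat G$ is negligible on compact subsets of $\R$. Let $X\in[T\ell,2T\ell]$. Interior analyticity of $u$ extends $G$ holomorphically, with a bound $\lambda^{C_T}$, to a square of half-side $c\ell$ centred at $X$, where $c\le1/2$. For each fixed $N$,
\[
G(X)=\int_\R G(X+Y)\frac{\sin NY}{\pi Y}e^{-NY^2/\ell}\,dY+O(h^{c^2N-C_T}).
\]
Indeed, split the sine into exponentials and move the two contours to the upper and lower halves of the boundary of the square. The residue at $Y=0$ gives $G(X)$.

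The Fourier transform of the kernel is $O(h^{N/4-1})$ in $L^2(|\xi|>2N)$. By Plancherel's theorem, the integral is therefore $O(h^{N/4-C})$. Since $N$ is arbitrary, $f$ is negligible at distances between $Th\ell$ and $2Th\ell$ from the corner. By interpolation, so are its derivatives.

Use polar coordinates $(\varrho,\phi)$ at the corner, with $\Gamma$ at $\phi=0$, the stalk wall at $\phi=-\pi/2$, and the underside of the cap at $\phi=\pi$. Odd reflections extend $u$ to all $\phi\in\R$. The function
\[
\tau^{-1}\bigl(u(\varrho,\phi)+u(\varrho,-\phi)\bigr)
\]
solves the Helmholtz equation, with Cauchy data $(2f,0)$ on $\phi=0$.

We now use H\"older stability for the Cauchy problem \cite{ARRV}. If a harmonic function on a fixed connected domain has norm at most $Q$, and its Cauchy data on a fixed interior piece of a plane have size $\varepsilon\le Q$, then it is $O(\varepsilon^\theta Q^{1-\theta})$ on each compact subset, for some $\theta>0$. Multiply our function by $e^{\sqrt E x_3}$ to make it harmonic in three variables, and rescale lengths by $Th\ell$. This costs only a power of $\lambda$. It follows that the function is negligible on
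\[
\Omega_T=\{\tfrac54Th\ell\le\varrho\le\tfrac74Th\ell,\ \tfrac{3\pi}4\le\phi\le\pi\}.
\]
On $\Omega_T$ we have $u(\varrho,-\phi)=-u(\varrho,\phi-\pi)$, which is a value of $-\tau z$ in the stalk. Therefore $\|v/\tau\|_{L^2(\Omega_T)}\le2\|z\|+O(h^\infty)\le\lambda^C$, with $C$ independent of $T$. But $r\geq r_1+cTh\ell$ on $\Omega_T$, so the same norm is at least $\lambda^{cT-C}$. For large $T$ this is a contradiction.
\end{proof}

\end{document}
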